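\documentclass[12pt]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Example}[Thm]{Example}
\newtheorem{Question}{Question}

\newcommand{\e}{\varepsilon}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Pol}{\mathcal{P}}
\newcommand{\Cone}{\mathcal{C}}
\newcommand{\wh}{\widehat}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title[$p$-Sidon sets are $\Lambda(q)$ sets for $p<4/3$]
{$p$-Sidon sets are $\Lambda(q)$ sets for $p<4/3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Rudin proved that Sidon sets are $\Lambda(q)$ sets for every $q<\infty$.
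We prove that the same is true for the $p$-Sidon sets with $1<p<4/3$ in the dual of any compact
abelian group, and that their $\Lambda(q)$ constants are $O(q^{p/(4-2p)})$.
The exponent is optimal, and this rate of growth characterizes the $p$-Rider sets.
For $4/3\leq p<2$ we obtain a weaker inequality, and the $\Lambda(q)$ property remains open.
As a consequence, for $p<4/3$ a $p$-Sidon set spans a dispersed subspace of $L_q$ for every
$q<\infty$.
\end{abstract}

\maketitle

\thispagestyle{empty}

\section{Introduction}

Gonz\'alez, Mart\'\i nez-Abej\'on and Martin\'on \cite{GMM} studied the strongly embedded
subspaces of $L_q$ by testing them against disjoint sequences and functions of small support.
They showed that these subspaces are the \emph{dispersed} ones, those containing no almost
disjoint sequence.
The subspace spanned by a set of characters $E$ is strongly embedded in $L_q$ exactly when $E$ is
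a $\Lambda(q)$ set.
Here we test such subspaces against densities concentrated on small sets, in order to decide
whether a \emph{$p$-Sidon set} has to be a $\Lambda(q)$ set.

For $p=1$ the answer is classical.
Rudin \cite{Rudin} proved that $\|f\|_q\leq C\sqrt q\,\|f\|_2$ for the polynomials $f$ with
spectrum in a Sidon set, and Pisier \cite{Pisier} proved that this inequality characterizes Sidon
sets.
For $1<p<2$, Rudin's argument only gives $\|f\|_q\leq C\sqrt q\,\|\wh f\|_\alpha$ with
$\alpha=2p/(3p-2)<2$, as shown by Edwards and Ross \cite{ER}.
Rodr\'\i guez-Piazza \cite{RP} proved that the latter inequality characterizes the
\emph{$p$-Rider sets}, a class that contains the $p$-Sidon sets and their finite unions.
Since $\alpha<2$, it does not give the $\Lambda(q)$ property.
That property is known for particular families: subsets of a Walsh chaos of fixed order, for which
Blei and Janson \cite{Blei-book,BJ} relate the growth of the constants to the combinatorial
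dimension, and the random sets of Li, Queff\'elec and Rodr\'\i guez-Piazza \cite{LQR}.
To our knowledge, there was no $p>1$ for which every $p$-Sidon set was known to be a $\Lambda(2)$
set.

We answer the question for $1<p<4/3$.
Writing $d=p/(2-p)$, we show that in this range a set is $p$-Rider if and only if
$\|f\|_q\leq Cq^{d/2}\|f\|_2$ for every $q\geq 2$ and every polynomial $f$ with spectrum in it
(Theorem \ref{thm:char}).
In particular, $p$-Sidon sets are $\Lambda(q)$ sets for all $q<\infty$, and the measures with
spectrum in them are exponentially integrable functions.
These facts follow from an estimate valid for all $1<p<2$: on a $p$-Rider set,
$\|f\|_q\leq Cq^{d/r}\|\wh f\|_{r'}$ whenever $r\geq 2$ and $r>d$ (Theorem \ref{thm:main}).
The inequality of Edwards and Ross is the case $r=2d$.
The structure theorem of Bloom \cite{Bloom} for large spectra, which refines that of Chang
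\cite{Chang}, leads to exponents $r>d+1$, so it does not reach $r=2$.
We do not settle the question for $p\geq 4/3$.
The threshold $4/3$ also appears in the work of Lef\`evre and Rodr\'\i guez-Piazza \cite{LR}, who
proved that below it every $p$-Rider set is $t$-Sidon for $t>d$.

The strategy of testing against concentrated functions has a loose parallel in \cite{GMM}.
Our test functions are ferromagnetic Gibbs densities, chosen because they satisfy the correlation
inequality of Ginibre \cite{Ginibre}.
If a polynomial has large moments, that inequality shows that a random sum of frequencies has many
representations, and conditioning on the sum produces a small subset on which the inequality of
Edwards and Ross can be applied efficiently.
The entropy tools in this step are borrowed: the duality between multilinear and entropy
inequalities \cite{CC}, the conditioning on sums used in \cite{Tao,GGMT}, and the removal of
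correlations by revealing some of the variables \cite{RT}.
\medskip

In what follows $G$ is an infinite compact abelian group with Haar probability $m$, and $\Gamma$ is
its dual group.
Both are written additively, and $e_\gamma$ is the character $\gamma$ regarded as a function on $G$.
For $E\subset\Gamma$, we denote by $\Pol_E$ the linear span of $\{e_\gamma:\gamma\in E\}$ and by
$L_q^E$ its closure in $L_q(G)$.
The set $E$ is a \emph{$\Lambda(q)$ set} if $\|\cdot\|_q$ and $\|\cdot\|_{q/2}$ are equivalent on
$\Pol_E$.
We write $\|\wh f\|_s$ for the norm of the Fourier coefficients of $f$ in $\ell_s(\Gamma)$, and $r'$
for the exponent conjugate to $r$.

Random variables take finitely many values, and $H$ is the Shannon entropy with natural logarithms.
Besides the chain rule and the fact that conditioning does not increase entropy, we use the
following consequence of Jensen's inequality: if $c\geq 0$ is a summable function which is positive
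on the range of $X$, then
\begin{equation}\label{eq:gibbs}
H(X)+\Ex\log c(X)\leq \log\sum_x c(x).
\end{equation}

\section{Moment estimates for $p$-Rider sets}

Given a polynomial $f$ and a choice of signs $\e=(\e_\gamma)$, we set
$f_\e=\sum_\gamma\e_\gamma\wh f(\gamma)e_\gamma$.
Averages over $\e$ refer to independent symmetric signs.

\begin{Def}
Let $1<p<2$.
A set $E\subset\Gamma$ is \emph{$p$-Sidon} if there is $C>0$ such that
$\|\wh f\|_p\leq C\|f\|_\infty$ for all $f\in\Pol_E$.
It is \emph{$p$-Rider} if there is $C>0$ such that $\|\wh f\|_p\leq C\,\Ex\|f_\e\|_\infty$ for all
$f\in\Pol_E$.
\end{Def}

Clearly $p$-Sidon sets are $p$-Rider.
To each $1<p<2$ we attach the numbers
$$
d=\frac{p}{2-p}\quad\text{and}\quad \alpha=\frac{2p}{3p-2},\qquad\text{so that}\quad
\frac1\alpha=\frac12+\frac1{p'}=1-\frac1{2d}.
$$
Observe that $d>1$, and that $d<2$ if and only if $p<4/3$.

The only property of $p$-Rider sets that we need is the following one, which comes from
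\cite{ER,RP}.
We include its short proof.

\begin{Prop}\label{prop:ER}
If $E$ is a $p$-Rider set, then there is $M>0$ such that
\begin{equation}\label{eq:ER}
\|f\|_q\leq M\sqrt q\,\|\wh f\|_\alpha\qquad (f\in\Pol_E,\ 2\leq q<\infty).
\end{equation}
\end{Prop}
\begin{proof}
Let $f\in\Pol_E$ with $\|\wh f\|_\alpha=1$, and let $A$ be the support of $\wh f$.
For $\gamma\in A$ we write $\wh f(\gamma)=b_\gamma c_\gamma$ with
$b_\gamma=|\wh f(\gamma)|^{\alpha/p'}$, so that $\|b\|_{p'}=\|c\|_2=1$.
We have $|\sum_\gamma b_\gamma\wh g(\gamma)|\leq C\,\Ex\|g_\e\|_\infty$ for $g\in\Pol_A$.
Thus the Hahn--Banach theorem, applied in $L_1(\{-1,1\}^A;C(G))$, gives measures $\nu_\e$ on $G$
with $\|\nu_\e\|\leq C$ and $\Ex\,\e_\gamma\wh{\nu_\e}(\gamma)=b_\gamma$ for $\gamma\in A$.

Taking $g=\sum_\gamma c_\gamma e_\gamma$ we get $f=\Ex(g_\e*\nu_\e)$, and Khintchine's inequality
yields $\|f\|_q\leq C\,\Ex\|g_\e\|_q\leq C\sqrt q$.
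\end{proof}

Next we describe the test functions.
Let $\Cone$ be the set of polynomials $F$ such that $\wh F(\gamma)=\wh F(-\gamma)\geq 0$ for every
$\gamma\in\Gamma$.
It is the convex cone generated by the functions $\re e_\gamma$, and it is stable under products.

\begin{Def}
A \emph{ferromagnetic density} is a function of the form $\varphi=e^F/\int e^F dm$ with
$F\in\Cone$.
\end{Def}

Expanding the exponential, we see that $\wh\varphi$ is even and takes its values in $[0,1]$.
The following inequality is due to Ginibre \cite{Ginibre}.
We adapt his argument so that it covers every group $G$.

\begin{Lemma}[Correlation inequality]\label{lemma:ginibre}
Let $\varphi$ be a ferromagnetic density and let $\gamma_1,\dots,\gamma_k\in\Gamma$.
Then
$$
2^{-k}\sum_{\sigma\in\{-1,1\}^k}\wh\varphi(\sigma_1\gamma_1+\dots+\sigma_k\gamma_k)\geq
\wh\varphi(\gamma_1)\cdots\wh\varphi(\gamma_k).
$$
\end{Lemma}
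\begin{proof}
The left hand side is $\int\varphi\prod_i\re e_{\gamma_i}\,dm$.
By induction, it is enough to show that
$\int P_1P_2\varphi\,dm\geq\int P_1\varphi\,dm\int P_2\varphi\,dm$ for $P_1,P_2\in\Cone$.
This amounts to
\begin{equation}\label{eq:cov}
\iint\big(P_1(x)-P_1(y)\big)\big(P_2(x)-P_2(y)\big)e^{F(x)+F(y)}\,dm(x)\,dm(y)\geq 0,
\end{equation}
and by bilinearity we may assume that $P_j=\re e_{\eta_j}$ for $j=1,2$.

If $u,v,t$ are independent and uniformly distributed on $G$, then $(x,y)=(u+v+t,u-v)$ is uniformly
distributed on $G\times G$.
We fix $t$, choose for each $\gamma$ a square root $z_\gamma$ of $e_\gamma(t)$, and set
$\psi_\gamma=z_\gamma e_\gamma$.
Then $e_\gamma(x)=\psi_\gamma(u)\psi_\gamma(v)$ and
$e_\gamma(y)=\psi_\gamma(u)\overline{\psi_\gamma(v)}$, hence
\begin{align*}
\re e_\gamma(x)+\re e_\gamma(y)&=2\re\psi_\gamma(u)\,\re\psi_\gamma(v),\\
\re e_\gamma(x)-\re e_\gamma(y)&=-2\im\psi_\gamma(u)\,\im\psi_\gamma(v).
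\end{align*}
The two minus signs coming from $P_1$ and $P_2$ cancel.
So the integrand in \eqref{eq:cov} is a uniformly convergent series, with non-negative
coefficients, of terms $\Psi(u)\Psi(v)$ with $\Psi$ real.
Its integral with respect to $(u,v)$ is therefore non-negative for each $t$, and \eqref{eq:cov}
follows.
\end{proof}

We shall apply moment inequalities through the following entropy formulation, which is an instance
of the duality in \cite{CC}.

\begin{Lemma}\label{lemma:entropy}
Let $A\subset\Gamma$ be finite, $l\in\N$ and $s\geq 1$, and suppose that
$\|f\|_{2l}\leq D\|\wh f\|_s$ for $f\in\Pol_A$.
If $R_1,\dots,R_l$ are random elements of $A$, possibly dependent, then
$$
2H(R_1,\dots,R_l)-H(R_1+\dots+R_l)\leq\frac2s\sum_{i=1}^lH(R_i)+2l\log D.
$$
\end{Lemma}
\begin{proof}
Let $R=(R_1,\dots,R_l)$ and $S=R_1+\dots+R_l$.
We denote by $p_i$ the law of $R_i$ and set $f_i=\sum_\gamma p_i(\gamma)^{1/s}e_\gamma$.
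The Fourier coefficients of $f_1\cdots f_l$ are
$$
c(\eta)=\sum_{\gamma_1+\dots+\gamma_l=\eta}\ \prod_{i=1}^lp_i(\gamma_i)^{1/s},
$$
and H\"older's inequality gives $\sum_\eta c(\eta)^2\leq\prod_i\|f_i\|_{2l}^2\leq D^{2l}$.

Applying \eqref{eq:gibbs} to the law of $R$ given $S=\eta$ and averaging over $\eta$, we obtain
$$
H(R\mid S)-\frac1s\sum_{i=1}^lH(R_i)\leq\Ex\log c(S).
$$
Applying it to $S$, we obtain $H(S)+2\,\Ex\log c(S)\leq 2l\log D$.
Since $H(R\mid S)=H(R)-H(S)$, these two inequalities give the result.
\end{proof}

For a non-empty finite symmetric set $A\subset\Gamma$, an exponent $2\leq r<\infty$ and $l\in\N$,
we consider the quantity
$$
\lambda_l=\lambda_l(A,r):=\max\big\{\|f\|_{2l}: f\in\Pol_A,\ \|\wh f\|_{r'}\leq 1\big\}.
$$
Note that $1\leq\lambda_l\leq|A|^{1/r}$.
The next lemma turns a large moment into a ferromagnetic density that has large Fourier
coefficients on $A$ and is not too concentrated.

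\begin{Lemma}[Test density]\label{lemma:test}
Let $0<\theta<1$, and suppose that $n\in\N$ satisfies $\lambda_l\leq(l/n)^\theta\lambda_n$ for all
$l\in\N$.
Then there exists a ferromagnetic density $\varphi$ such that
$$
\Big(\sum_{\gamma\in A}\wh\varphi(\gamma)^r\Big)^{1/r}\geq\frac{\lambda_n}{2e}
\qquad\text{and}\qquad \log\|\varphi\|_2^2\leq C_\theta\, n,
$$
where $C_\theta$ depends only on $\theta$.
\end{Lemma}
\begin{proof}
Let $f$ be a polynomial at which $\lambda_n$ is attained, and define $F\in\Cone\cap\Pol_A$ by
$\wh F(\gamma)=(|\wh f(\gamma)|+|\wh f(-\gamma)|)/2$.
Then $\|\wh F\|_{r'}\leq 1$.
Moreover $\|F\|_{2n}\geq\lambda_n/2$, because $2\wh F\geq|\wh f|$ and $2n$ is an even integer.
We set
$$
t=\frac{4en}{\lambda_n},\qquad \Phi(\tau)=\int e^{\tau F}dm,\qquad
\varphi=\frac{e^{tF}}{\Phi(t)}.
$$
All the moments of $F$ are non-negative, so
$$
\Phi(t)\geq\frac{(t\|F\|_{2n})^{2n}}{(2n)!}\geq\frac{(2en)^{2n}}{(2n)^{2n}}=e^{2n}.
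$$
Since $\int e^{-tF}\varphi\,dm=1/\Phi(t)$, Jensen's inequality gives
$t\int F\varphi\,dm\geq\log\Phi(t)\geq 2n$.
Hence $\sum_{\gamma\in A}\wh F(\gamma)\wh\varphi(\gamma)\geq\lambda_n/(2e)$, and the first estimate
follows from H\"older's inequality.

For the second one, we use $e^x\leq 2\cosh x$ and $(2l)!\geq(2l/e)^{2l}$ to get
$$
\|\varphi\|_2^2\leq\Phi(2t)\leq 2+2\sum_{l=1}^\infty\frac{(2t\lambda_l)^{2l}}{(2l)!}
\leq 2+2\sum_{l=1}^\infty\Big(4e^2\Big(\frac nl\Big)^{1-\theta}\Big)^{2l}.
$$
Let $\kappa=(8e^2)^{1/(1-\theta)}$.
For $l\geq\kappa n$, the $l$-th term of the last series is at most $4^{-l}$.
For $l<\kappa n$ it is at most $(4e^2)^{2\kappa n}e^{2n}$, because $(n/l)^{(1-\theta)l}\leq e^n$.
Thus $\|\varphi\|_2^2\leq 3+2\kappa n(4e^2)^{2\kappa n}e^{2n}$.
\end{proof}

Now we sample frequencies according to the Fourier coefficients of the test density.
The resulting variables are nearly independent, and their sum has small entropy.

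\begin{Lemma}\label{lemma:sample}
Let $\varphi$ be a ferromagnetic density such that $W=\sum_{\gamma\in A}\wh\varphi(\gamma)^r>0$,
and let $\pi(\gamma)=\wh\varphi(\gamma)^r/W$ for $\gamma\in A$.
Let $h$ be the entropy of $\pi$, and let
$u=-2\sum_{\pi(\gamma)>0}\pi(\gamma)\log\wh\varphi(\gamma)$.
For each $k\in\N$ there exist exchangeable random elements $Y_1,\dots,Y_k$ of $A$, each one with law
$\pi$, such that
\begin{enumerate}
  \item $H(Y_1,\dots,Y_k)\geq k(h-\log 2)$;
  \item $H(Y_1+\dots+Y_k)\leq ku+\log\|\varphi\|_2^2$.
\end{enumerate}
\end{Lemma}
\begin{proof}
Let $X_1,\dots,X_k$ be independent with law $\pi$.
By Lemma \ref{lemma:ginibre}, the set of $\sigma\in\{-1,1\}^k$ satisfying
$$
\wh\varphi(\sigma_1X_1+\dots+\sigma_kX_k)\geq\wh\varphi(X_1)\cdots\wh\varphi(X_k)
$$
is non-empty.
Given $X_1,\dots,X_k$, we choose $\sigma$ uniformly in this set and put $Y_i=\sigma_iX_i$.
The construction is invariant under permutations of the indices, so the $Y_i$ are exchangeable.
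As $\wh\varphi$ is even, $\sigma$ and $-\sigma$ are equally likely.
Thus the law of $Y_i$ is symmetric, and it gives each set $\{\gamma,-\gamma\}$ the same mass as the
symmetric law $\pi$.
Hence $Y_i$ has law $\pi$.

(1) Since $X_i=\pm Y_i$, we have
$\Pb(Y_1=\gamma_1,\dots,Y_k=\gamma_k)\leq 2^k\prod_i\pi(\gamma_i)$.
It is enough to take logarithms and average.

(2) The sum $S=Y_1+\dots+Y_k$ satisfies $\Ex\log\wh\varphi(S)^2\geq-ku$ by the choice of $\sigma$.
So the result follows from \eqref{eq:gibbs} with $c=\wh\varphi^{\,2}$ and Parseval's identity.
\end{proof}

We are ready to prove the main estimate.

\begin{Thm}\label{thm:main}
Let $1<p<2$ and let $E\subset\Gamma$ satisfy \eqref{eq:ER}; for instance, let $E$ be a $p$-Rider
set.
If $2\leq r<\infty$ and $r>d$, then
$$
\|f\|_q\leq C M^{2d/r}q^{d/r}\,\|\wh f\|_{r'}\qquad(f\in\Pol_E,\ 2\leq q<\infty),
$$
where $C$ depends only on $p$ and $r$.
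\end{Thm}
\begin{proof}
By conjugation, $-E$ also satisfies \eqref{eq:ER}, so $E\cup(-E)$ satisfies it with constant $2M$.
It is therefore enough to consider a non-empty finite symmetric set $A$ satisfying \eqref{eq:ER},
and to prove that $\lambda_l^r\leq CM^{2d}l^d$ for all $l\in\N$, with $C$ depending only on $p$
and $r$.
The statement then follows by taking $l=\lceil q/2\rceil$.
In the rest of the proof, $O(\cdot)$ denotes a non-negative term whose implied constant depends
only on $p$ and $r$.

The sequence $(\lambda_l)$ is bounded, so $\lambda_l^r/l^d$ attains its maximum at some $n\in\N$,
and we only have to show that
\begin{equation}\label{eq:goal}
\lambda_n^r\leq CM^{2d}n^d.
\end{equation}
With $\theta=d/r<1$ we have $\lambda_l\leq(l/n)^\theta\lambda_n$ for all $l$.
Let $\varphi$ be the density given by Lemma \ref{lemma:test}, and let $W$, $\pi$, $h$, $u$ and
$Y=(Y_1,\dots,Y_{2n})$ be as in Lemma \ref{lemma:sample} with $k=2n$.
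We set
$$
S=Y_1+\dots+Y_{2n},\qquad w=\log W,\qquad v=h-u.
$$
The definition of $\pi$ gives $h=w+ru/2$.
Since $u\geq 0$ and $r\geq 2$, it follows that
\begin{equation}\label{eq:v}
v\geq w\qquad\text{and}\qquad \frac{2}{r'}\,h+\frac2r\,w=2h-u=h+v.
\end{equation}
Moreover, Lemmas \ref{lemma:test} and \ref{lemma:sample} give
\begin{equation}\label{eq:start}
H(Y)\geq 2nh-O(n)\qquad\text{and}\qquad H(S)\leq 2nu+O(n).
\end{equation}

For $l\leq 3n$ we have $\lambda_l\leq 3\lambda_n\leq 6eW^{1/r}$, hence $\log\lambda_l\leq w/r+3$.
By Lemma \ref{lemma:entropy} and \eqref{eq:v}, any $l\leq 3n$ random elements $R_1,\dots,R_l$ with
law $\pi$ satisfy
\begin{equation}\label{eq:BL}
2H(R_1,\dots,R_l)-H(R_1+\dots+R_l)\leq l(h+v+6).
\end{equation}
Applying this to $Y$ and using \eqref{eq:start}, we get
\begin{equation}\label{eq:S}
H(S)\geq 4nh-2n(h+v)-O(n)=2nu-O(n).
\end{equation}
\medskip

Next we show that the partial sum $V=Y_{n+1}+\dots+Y_{2n}$ satisfies
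\begin{equation}\label{eq:V}
H(V)\leq nu+O(n).
\end{equation}
Let $Y'$ be such that, given $S$, the vectors $Y$ and $Y'$ are independent and identically
distributed.
Then $Y'_1+\dots+Y'_{2n}=S$, and \eqref{eq:start} gives
$$
H(Y,Y')=2H(Y)-H(S)\geq 2n(h+v)-O(n).
$$
The vector $R=(-Y_1,\dots,-Y_n,Y'_1,\dots,Y'_{2n})$ has $3n$ coordinates, each one with law $\pi$,
and their sum is $V$.
So \eqref{eq:BL} gives
$$
2H(R)\leq 3n(h+v)+H(V)+O(n).
$$
On the other hand, $V$ is a function of $R$ and also a function of $(Y_{n+1},\dots,Y_{2n})$, hence
$$
H(Y,Y')\leq H(R)+H(Y_{n+1},\dots,Y_{2n}\mid V)\leq H(R)+nh-H(V).
$$
Combining the last three inequalities we obtain
$$
4n(h+v)\leq 3n(h+v)+2nh-H(V)+O(n),
$$
which is \eqref{eq:V} because $h-v=u$.
\medskip

Now we condition on the sum.
Let $b_0=0$ and $b_j=H(Y_1,\dots,Y_j\mid S)$ for $1\leq j\leq 2n$.
The pair $((Y_1,\dots,Y_n),S)$ determines and is determined by $((Y_1,\dots,Y_n),V)$.
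Thus \eqref{eq:S} and \eqref{eq:V} give
$$
b_n\leq nh+H(V)-H(S)\leq nv+O(n),
$$
while \eqref{eq:start} gives
$$
b_{2n}=H(Y)-H(S)\geq 2nv-O(n).
$$
The variables $Y_i$ remain exchangeable given $S$.
Hence the increments $b_{j+1}-b_j=H(Y_{j+1}\mid S,Y_1,\dots,Y_j)$ are non-increasing in $j$.
Denoting $Z=(S,Y_1,\dots,Y_n)$, we conclude that
\begin{align*}
H(Y_{n+1},\dots,Y_{2n}\mid Z)&=b_{2n}-b_n\geq nv-O(n),\\
H(Y_i\mid Z)&=b_{n+1}-b_n\leq b_n/n\leq v+O(1)\qquad(n<i\leq 2n).
\end{align*}

Finally we use \eqref{eq:ER} with $q=2n$.
Given $Z$, the sum $Y_{n+1}+\dots+Y_{2n}$ is constant.
We apply Lemma \ref{lemma:entropy}, with $l=n$, $s=\alpha$ and $D=M\sqrt{2n}$, to the conditional
law of $(Y_{n+1},\dots,Y_{2n})$ given each value of $Z$.
Averaging over $Z$ we get
$$
2H(Y_{n+1},\dots,Y_{2n}\mid Z)\leq\frac2\alpha\sum_{i=n+1}^{2n}H(Y_i\mid Z)+2n\log(M\sqrt{2n}),
$$
and therefore
$$
v\leq\frac v\alpha+\log(M\sqrt{2n})+O(1).
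$$
Since $1-1/\alpha=1/(2d)$, this means that $v\leq d\log(M^2n)+O(1)$.
As $\lambda_n^r\leq(2e)^rW\leq(2e)^re^v$, we have proved \eqref{eq:goal}.
\end{proof}

For $p\geq 4/3$ the exponent $r=2$ is excluded, but the theorem still has the following
consequences.

\begin{Cor}\label{cor:large-p}
Let $4/3\leq p<2$, let $E$ be a $p$-Rider set and let $d<r<\infty$.
\begin{enumerate}
  \item If $g\in L_t(G)$ for some $t>1$, then $\sum_{\gamma\in E}|\wh g(\gamma)|^r<\infty$.
  \item There is $C>0$ such that $\|f\|_q\leq Cq^{d/r}|A|^{1/2-1/r}\|f\|_2$ for every finite set
  $A\subset E$, every $f\in\Pol_A$ and every $2\leq q<\infty$.
\end{enumerate}
\end{Cor}
\begin{proof}
(1) We may assume that $t\leq 2$.
By Theorem \ref{thm:main}, $|\int f\overline g\,dm|\leq C\|\wh f\|_{r'}\|g\|_t$ for
$f\in\Pol_E$, and the result follows by duality.

(2) Use Theorem \ref{thm:main} and the inequality $\|\wh f\|_{r'}\leq|A|^{1/2-1/r}\|\wh f\|_2$.
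\end{proof}

In particular, for fixed $q$, the $\Lambda(q)$ constants of the $N$-element subsets of a
$4/3$-Rider set grow more slowly than any power of $N$.

\begin{Question}\label{Q1}
Let $4/3\leq p<2$.
Is every $p$-Sidon set a $\Lambda(q)$ set for all $q<\infty$?
\end{Question}

The hypothesis $r>d$ was needed only to bound $\|\varphi\|_2$ in Lemma \ref{lemma:test}.
When $r=2$ and $d\geq 2$, moments of order $q^{d/2}$ do not control all the exponential moments, so
Question \ref{Q1} seems to require different test functions.

\section{$p$-Rider sets for $p<4/3$}

In this section $d<2$, so we can take $r=2$ in Theorem \ref{thm:main}.

A set $B\subset\Gamma$ is called \emph{quasi-independent} if no non-empty sum of the form
$\pm\gamma_1\pm\dots\pm\gamma_k$, with distinct $\gamma_i\in B$, is equal to $0$.
For the converse implications we rely on the following result of Rodr\'\i guez-Piazza \cite{RP};
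see also \cite{LQR}.

\begin{Prop}\label{prop:RP}
Let $1<p<2$.
For a set $E\subset\Gamma$, the following assertions are equivalent:
\begin{enumerate}
  \item $E$ is a $p$-Rider set.
  \item $E$ satisfies \eqref{eq:ER} for some $M>0$.
  \item There is $c>0$ such that every finite set $A\subset E\setminus\{0\}$ contains a
  quasi-independent set with at least $c|A|^{1/d}$ elements.
\end{enumerate}
\end{Prop}

The next theorem extends the characterization of Sidon sets due to Rudin and Pisier, which
corresponds to $d=1$.
Its third assertion quantifies how far $L_2^E$ stays from the functions of small support.

\begin{Thm}\label{thm:char}
Let $1<p<4/3$ and $d=p/(2-p)$.
For a set $E\subset\Gamma$, the following assertions are equivalent:
\begin{enumerate}
  \item $E$ is a $p$-Rider set.
  \item There is $C>0$ such that $\|f\|_q\leq Cq^{d/2}\|f\|_2$ for all $f\in\Pol_E$ and
  $2\leq q<\infty$.
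  \item There is $C>0$ such that, for all $f\in\Pol_E$ and all measurable sets $U\subset G$ with
  $m(U)>0$,
  $$
  \int_U|f|^2dm\leq C\,m(U)\Big(\log\frac e{m(U)}\Big)^d\,\|f\|_2^2.
  $$
  \item There is $c>0$ such that every finite set $A\subset E\setminus\{0\}$ contains a
  quasi-independent set with at least $c|A|^{1/d}$ elements.
\end{enumerate}
\end{Thm}
\begin{proof}
(1)$\Rightarrow$(2) is Theorem \ref{thm:main} with $r=2$, and (1)$\Leftrightarrow$(4) is contained
in Proposition \ref{prop:RP}.

(2)$\Rightarrow$(3) By H\"older's inequality,
$\int_U|f|^2dm\leq m(U)^{1-2/q}C^2q^d\|f\|_2^2$.
We take $q=2\log(e/m(U))$, for which $m(U)^{-2/q}\leq e$.

(3)$\Rightarrow$(2) Let $\|f\|_2=1$ and $\tau>0$.
Taking $U=\{|f|>\tau\}$ in (3), we get $m(U)\leq e\exp(-(\tau^2/C)^{1/d})$.
Integrating this bound against $q\tau^{q-1}d\tau$ gives (2).

(2)$\Rightarrow$(1) The map $\wh f\mapsto f$ has norm at most $Cq^{d/2}$ from $\ell_2(E)$ into
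$L_q(G)$, and norm at most $1$ from $\ell_1(E)$ into $L_\infty(G)$.
Since $1/\alpha=(1-1/d)+1/(2d)$, the Riesz--Thorin theorem gives
$$
\|f\|_q\leq\|f\|_{dq}\leq C^{1/d}\sqrt q\,\|\wh f\|_\alpha.
$$
Thus $E$ is $p$-Rider by Proposition \ref{prop:RP}.
\end{proof}

We can now state the answer to the question raised in the introduction.
Its proof uses only the implication (1)$\Rightarrow$(2), so it does not depend on Proposition
\ref{prop:RP}.

\begin{Cor}\label{cor:sidon}
Let $1<p<4/3$, and let $E$ be a $p$-Sidon set or, more generally, a $p$-Rider set.
\begin{enumerate}
  \item $E$ is a $\Lambda(q)$ set for every $q<\infty$.
  \item Every measure on $G$ with spectrum in $E$ has a density $f\in L_2^E$, and
  $\int\exp(c|f|^{2/d})\,dm<\infty$ for some $c>0$.
\end{enumerate}
\end{Cor}
\begin{proof}
(1) By Theorem \ref{thm:char} and H\"older's inequality, all the norms and quasi-norms
$\|\cdot\|_q$ with $0<q<\infty$ are equivalent on $\Pol_E$.

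(2) Let $\nu$ be such a measure, and let $(K_i)$ be an approximate identity consisting of
polynomials with $\|K_i\|_1\leq 1$.
By (1), $\|K_i*\nu\|_2\leq C\|K_i*\nu\|_1\leq C\|\nu\|$.
Hence $\wh\nu\in\ell_2(E)$, and $\nu$ has a density $f\in L_2^E$.
The inequality in Theorem \ref{thm:char}(2) extends to $L_2^E$ by density.
Thus $\int|f|^{2k/d}dm\leq(C_fk)^k$ for $k\in\N$, and it remains to expand the exponential.
\end{proof}

\begin{Rem}
\emph{If $E$ is $p$-Sidon for every $p>1$, then Theorem \ref{thm:char} shows that its $\Lambda(q)$
constants are $O(q^{1/2+\delta})$ for every $\delta>0$.
Sets of integers that are $p$-Sidon for every $p>1$ and $\Lambda(q)$ for every $q<\infty$, but not
Sidon, were constructed in \cite{LQR}.
We see now that the second property is a consequence of the first one.}
\end{Rem}

Let us translate Corollary \ref{cor:sidon} into the language of \cite{GMM}.
A closed subspace of $L_q(G)$ is \emph{dispersed} if the distances to it from the terms of a
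normalized disjoint sequence never tend to zero.
By \cite[Theorem 2.8]{GMM}, an operator $T$ on $L_q(G)$ is \emph{disjointly non-singular} exactly
when $\liminf_n\|Tx_n\|>0$ for each normalized disjoint sequence $(x_n)$.
We obtain in addition that the unit ball is equi-integrable, which for $q\geq 2$ is a strictly
stronger property than being dispersed \cite{CG}.

\begin{Cor}
Let $1<p<4/3$, let $E$ be a $p$-Rider set and let $1\leq q<\infty$.
Then the unit ball of $L_q^E$ is equi-integrable in $L_q(G)$, and $\dist(x_n,L_q^E)\to 1$ for every
normalized disjoint sequence $(x_n)$ in $L_q(G)$.
In particular, $L_q^E$ is dispersed and the quotient map $L_q(G)\to L_q(G)/L_q^E$ is disjointly
non-singular.
\end{Cor}
\begin{proof}
By Corollary \ref{cor:sidon}, for $f\in L_q^E$ and a measurable set $U$ we have
$$
\|f\chi_U\|_q\leq m(U)^{1/(2q)}\|f\|_{2q}\leq C\,m(U)^{1/(2q)}\|f\|_q,
$$
which is the first claim.
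The sets $U_n=\{x_n\neq 0\}$ satisfy $m(U_n)\to 0$.
To compute $\dist(x_n,L_q^E)$ it is enough to consider $f\in L_q^E$ with $\|f\|_q\leq 2$, and then
$\|x_n-f\|_q\geq 1-\|f\chi_{U_n}\|_q\geq 1-2C\,m(U_n)^{1/(2q)}$.
\end{proof}

\begin{Question}
Does Theorem \ref{thm:char} hold for $4/3\leq p<2$?
\end{Question}

Only the implication (1)$\Rightarrow$(2) is in doubt, since the proofs of the other ones work for
all $1<p<2$.

The exponent $d/2$ cannot be lowered for any set that is $p$-Rider but not $p_1$-Rider for any
$p_1<p$.
Indeed, a smaller exponent would make the set $p_1$-Rider for some $p_1<p$, by the implication
(2)$\Rightarrow$(1).
For each $p$, the sets of combinatorial dimension $d$ constructed in \cite{BK} are $p$-Sidon sets
of this kind; see also \cite{Blei-book}.
We close with a case in which the computation is explicit.

\begin{Example}
\emph{Let $G$ be a countable product of copies of $\{-1,1\}$, and denote its coordinate functions by
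$x_{ij}$, $y_{ij}$, $z_{ij}$ with $i,j\in\N$.
Blei \cite{Blei} proved that the set $E$ of all the characters $x_{ij}y_{jk}z_{ki}$ is
$6/5$-Sidon.
Here $d=3/2$, so the $\Lambda(q)$ constants of $E$ are $O(q^{3/4})$.}

\emph{The polynomial $f_n=\sum_{i,j,k\leq n}x_{ij}y_{jk}z_{ki}$ has $\|f_n\|_2=n^{3/2}$, and it takes
the value $n^3$ on a set of measure $2^{-3n^2}$.
Hence, for $q=3n^2$,
$$
\|f_n\|_q\geq\frac{n^3}2=\frac12\Big(\frac q3\Big)^{3/4}\|f_n\|_2.
$$
So the rate of growth in Theorem \ref{thm:char} is attained.}
\end{Example}

\end{document}
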